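\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{restated*}{\restatedname}
\newcommand{\restatedname}{}
\newenvironment{restated}[1]{\renewcommand{\restatedname}{Theorem~\ref{#1}}\begin{restated*}}{\end{restated*}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
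\newcommand{\bm}{\mathbf{m}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sF}{\mathsf{F}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ori}{or}

\title[Real quiver varieties]{Real quiver varieties and quantum groups at a fourth root of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a real counterpart of Nakajima's theorem. The middle homology of split or quasi-split real quiver varieties, with coefficients in a tautological sign local system, is the Weyl module of Lusztig's quantum group at $\sqrt{-1}$. This holds integrally, for all symmetric Kac--Moody algebras and for their foldings by an involution. The divided powers act by real Hecke correspondences, and the intersection form yields the simple module in every characteristic. In particular, the top homology of a real Springer fiber of arbitrary Jordan type is a Specht module for the Hecke algebra at $q=-1$.
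\end{abstract}

\maketitle

\section{Introduction}

\emph{Quiver varieties} were introduced by Nakajima~\cite{N94,N98}, who showed that their middle homology groups form the integrable highest weight modules of a symmetric Kac--Moody algebra. In type $A$ they retract onto \emph{Springer fibers} and their partial flag versions~\cite{Maf}, and one recovers Springer's construction of the irreducible representations of the symmetric groups. These are statements about complex points.

The real points are tied to \emph{odd Khovanov homology}~\cite{ORS}. Lauda--Russell~\cite{LR} defined an odd cohomology of Springer fibers by generators and relations, with an action of the Hecke algebra at $q=-1$. Eberhardt--Naisse--Wilbert~\cite{ENW} proved that for two Jordan blocks it is the cohomology of the real Springer fiber, and they built the odd arc algebra from the components of this fiber, which are tori. They asked whether real Springer fibers with more Jordan blocks lead to odd $\mathfrak{sl}_N$-link homologies. They also named an obstacle: for $N>2$ the cohomology of $\bP^{N-1}(\bR)$ has torsion, and its rank is too small to match $\mathfrak{sl}_N$.

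Two further results point to roots of unity. Chen--Nadler~\cite{CN}, building on Grinberg~\cite{Gri}, showed that the Hecke algebra at $q=-1$ acts on the cohomology of real Springer fibers of split classical groups. Macerato--Taylor~\cite{MT} identified a block of perverse sheaves on the affine Grassmannian of $\mathrm{PGL}_2(\bR)$ with the principal block of quantum $\mathrm{SL}_2$ at a fourth root of unity.

\smallskip

In this paper we identify the representations carried by the real points, for all Jordan types and for all quivers without loops. Put $\zeta:=\sqrt{-1}$. The guiding identity is
\[
\chi\bigl(\bP^{N-1}(\bR)\bigr)=\zeta^{N-1}\,[N]_{v=\zeta}.
\]
It suggests that the small cohomology of real projective space reflects a quantum dimension at $\zeta$. We show that Nakajima's theorem holds over $\bR$ once the enveloping algebra is replaced by Lusztig's quantum group at $\zeta$. Our results concern the middle degree. We do not compute the homology in lower degrees, and we do not construct a link homology.

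\subsection*{Main results}

Fix a Cartan datum $(I,\cdot)$ with $i\cdot i\in\{2,4\}$ for all $i$, and a dominant weight $\lambda$. This covers all symmetric Kac--Moody algebras, and also the types $B$, $C$ and $F_4$. Placing real vector spaces at the vertices with $i\cdot i=2$ and complex ones at the other vertices, we obtain \emph{real quiver varieties} $\fM_\nu$. They are real symplectic manifolds of dimension $2D(\nu)$, and they carry a sign local system $\cO$ built from the tautological bundles. Let $R:=\bZ[\zeta]$, and let $V_R(\lambda)$ be the Weyl module of Lusztig's quantum group at $v=\zeta$.

\begin{restated}{thm:main}
The group $H_{D(\nu)}(\fM_\nu,\cO)$ is free, and its rank is the multiplicity of $\lambda-\nu$ in the integrable module of highest weight $\lambda$. The group $H_{D(\nu)-1}(\fM_\nu,\cO)$ is torsion-free. Characteristic cycles define an isomorphism
\[
\Phi:V_R(\lambda)\xrightarrow{\ \simeq\ }\bigoplus_\nu H_{D(\nu)}(\fM_\nu,\cO)\otimes R .
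\]
\end{restated}

The module structure is geometric:

\begin{restated}{thm:hecke}
Under $\Phi$, the divided powers $F_i^{(a)}$ and $E_i^{(a)}$ act by the real Hecke correspondences and their transposes, up to powers of $\zeta$ depending only on $i$, $a$ and the weight.
\end{restated}

If $i\cdot i=4$ for all $i$, then $\fM_\nu$ is a complex quiver variety, the parameters $v_i$ equal $-1$, and the two theorems reduce to Nakajima's. Outside this case the Weyl module is usually not simple, even in characteristic zero, and the topology detects this.

\begin{restated}{thm:simple}
Let $K$ be any field with a ring map $R\to K$. The quotient of $\bigoplus_\nu H_{D(\nu)}(\fM_\nu,\cO)\otimes K$ by the radical of the intersection form is the simple module of highest weight $\lambda$.
\end{restated}

In type $A$ we obtain a real Springer correspondence. Let $\fB_\gamma(\bR)$ be the real Springer fiber of a nilpotent matrix of Jordan type $\gamma\vdash n$.

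\begin{restated}{thm:springer}
The top integral homology of $\fB_\gamma(\bR)$ has the same rank as that of $\fB_\gamma(\bC)$. Over $R$ it is a Specht module for the Hecke algebra of $S_n$ at $q=-1$. Over $K$, the intersection form is nonzero exactly when the parts of $\gamma$ are distinct, and its nondegenerate quotients give every simple module once.
\end{restated}

We also characterize the composition algebra of a real quiver by nilpotency of characteristic cycles (Theorem~\ref{thm:microlocal}).

\smallskip

Over $\bC$ the irreducible components give a basis of the middle homology. Over $\bR$ this fails, since a component need not carry a cycle at all (Example~\ref{ex:nonorientable}). We therefore prove two matching bounds. The upper bound adapts the diagonal argument of Ellingsrud--Str{\o}mme~\cite{ES} and Nakajima~\cite{N01} to real points. For the lower bound we construct cycles from constructible functions on real quiver representations.

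Over $\bC$, the passage from Hall algebras to Lagrangian cycles goes back to Lusztig~\cite{L91} and Kashiwara--Saito~\cite{KSa}, and it was developed further by Hennecart~\cite{Hen} and Fang--Lan~\cite{FL}. Our raising operators on functions are those of Beilinson--Lusztig--MacPherson~\cite{BLM} and Zheng~\cite{Zhe}. The comparison between finite fields and $\bR$ follows Serre~\cite{Ser}.

\section{Real quiver varieties}\label{sec:varieties}

In this section we define the varieties and bound the rank of their middle homology from above.

\subsection{Quantum groups}

We follow~\cite{Lus}. Put $d_i:=i\cdot i/2\in\{1,2\}$, and choose a regular root datum with simple coroots $h_i$. We regard $\nu=\sum\nu_i i\in\mathbb N[I]$ as a sum of simple roots, so that $\langle h_i,j\rangle=i\cdot j/d_i$. Put $w_i:=\langle h_i,\lambda\rangle$, and let $m(\nu)$ be the multiplicity of $\lambda-\nu$ in the integrable simple module of highest weight $\lambda$ over the Kac--Moody algebra.

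Let $\cA:=\bZ[v^{\pm1}]$, $v_i:=v^{d_i}$ and $[n]_i:=(v_i^n-v_i^{-n})/(v_i-v_i^{-1})$. We write $\bff$ for the $\cA$-form of Lusztig's algebra. It is spanned by the monomials
\[
\theta_\bm=\theta_{i_1}^{(a_1)}\cdots\theta_{i_r}^{(a_r)},
\]
and $\bff\otimes\mathbb Q(v)$ is presented by the quantum Serre relations~\cite[33.1.3]{Lus}. We view $\bff$ as the integral Verma module of highest weight $\lambda$. Thus $F_i^{(a)}$ is left multiplication by $\theta_i^{(a)}$, and $E_i^{(a)}=E_i^a/[a]_i^!$, where $E_i1=0$ and
\begin{equation}\label{eq:verma}
E_i(\theta_jy)=\theta_jE_iy+\delta_{ij}\,[\langle h_i,\lambda-\nu\rangle]_i\,y
\qquad\text{for }y\in\bff_\nu .
\end{equation}
The \emph{Weyl module} is the quotient
\[
V_\cA(\lambda):=\bff\Big/\sum_{i\in I,\ a>w_i}\bff\,\theta_i^{(a)} .
\]
Its part of degree $\nu$ is a free $\cA$-module of rank $m(\nu)$ \cite[14.3.2, 14.4.11]{Lus}. The subscript $R$ denotes base change along $v\mapsto\zeta$.

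\subsection{The varieties}

Let $k'/k$ be a quadratic field extension. It is $\bC/\bR$ except in Section~\ref{sec:hall}, where we also use finite fields. Put $k_i:=k$ if $d_i=1$ and $k_i:=k'$ if $d_i=2$, and let $k_{ij}$ be the larger of $k_i$ and $k_j$. Join two vertices $i\neq j$ by $-i\cdot j/[k_{ij}:k]$ edges. Our orientations $\Omega$ of this graph always come from a total order on $I$.

Let $V_i$ and $W_i$ be $k_i$-vector spaces of dimensions $\nu_i$ and $w_i$. Put $G:=\prod_i\mathrm{GL}_{k_i}(V_i)$ and
\[
E=E_\Omega(\nu):=\bigoplus_{(i\to j)\in\Omega}\Hom_{k_{ij}}(V_i\otimes_{k_i}k_{ij},V_j\otimes_{k_j}k_{ij})\ \oplus\ \bigoplus_i\Hom_{k_i}(V_i,W_i).
\]
By the trace pairing, a point of $T^*E$ is a triple $p=(x,s,t)$. Here $x$ consists of a map in each direction along each edge, $s:W\to V$ and $t:V\to W$. The components of $p$ involving $V_i$ form $k_i$-linear maps
\[
V_i\xrightarrow{\ \alpha_i\ }N_i\xrightarrow{\ \beta_i\ }V_i,
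\qquad
N_i:=W_i\oplus\bigoplus_{\text{edges }i\text{---}j}V_j\otimes_{k_j}k_{ij}.
\]
We absorb the usual signs into $\beta_i$, so that the moment map is $\mu=(\beta_i\alpha_i)_i$. Note that
\begin{equation}\label{eq:dimN}
\dim_{k_i}N_i=\langle h_i,\lambda-\nu\rangle+2\nu_i .
\end{equation}
A graded subspace of $V$ is \emph{invariant} if $x$ preserves it. The point $p$ is \emph{stable} if no nonzero invariant subspace lies in $\ker t$. A \emph{subobject} of $p$ is its restriction to an invariant subspace containing $\im s$.

\begin{defn}
For $k=\bR$, the \emph{real quiver variety} and its \emph{core} are
\[
\fM_\nu:=\{p\text{ stable}\mid\mu(p)=0\}/G,\qquad
\fL_\nu:=\{p\in\fM_\nu\mid s=0\text{ and }x\text{ is nilpotent}\}.
\]
We put $D=D(\nu):=\dim_\bR E-\dim_\bR G$. Regarding the $V_i$ as tautological bundles, with orientation local systems $\ori(V_i)$, we put
\[
\cO:=\bigotimes_{d_i=1}\ori(V_i)^{\otimes\langle h_i,\lambda-\nu\rangle}.
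\]
\end{defn}

By~\eqref{eq:dimN}, $\cO$ is associated with the character by which $G$ acts on the orientations of $E$.

Complexifying replaces the graph by the \emph{unfolded graph}, which has $d_i$ vertices over $i$ and $[k_{ij}:k]$ edges over each edge between $i$ and $j$. We get Nakajima's varieties $\fL_\nu(\bC)\subset\fM_\nu(\bC)$ for the unfolded graph. Galois conjugation acts by conjugating coordinates and applying the involution of this graph. The group acts freely and properly on the stable locus, so by Hilbert's Theorem~90 the fixed points are $\fL_\nu\subset\fM_\nu$. In particular $\fM_\nu$ is a symplectic, hence oriented, manifold of dimension $2D$.

Scaling the fibers of $T^*E$ defines a $\mathbb G_m$-action. Since $\Omega$ is acyclic, $\fL_\nu(\bC)$ is the set of points having a limit at $\infty$, and it is projective~\cite[\S5]{N94}. The action of $\bR_{>0}$ shrinks $\fM_\nu$ towards the compact semialgebraic set $\fL_\nu$. Hence the inclusion is a homotopy equivalence, and we identify their homology groups.

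Reversing some arrows replaces $E_\Omega=E_0\oplus E_1$ by $E_{\Omega'}=E_0\oplus E_1^*$. We identify the two cotangent bundles by
\begin{equation}\label{eq:rotate}
T^*E_1\to T^*E_1^*,\qquad(e,\xi)\mapsto(\xi,-e).
\end{equation}
This preserves the symplectic form, the $G$-action and invariant subspaces. Thus $\fM_\nu$, $\fL_\nu$ and $\cO$ do not depend on $\Omega$.

We will use the following observation twice. Let $p$ be a subobject of $p^+$ with $V^+/V$ concentrated at $i$, and suppose that $\alpha_i^+$ is injective. Then
\begin{equation}\label{eq:stable}
p\text{ is stable}\iff p^+\text{ is stable}.
\end{equation}
Indeed, if $p$ is stable, an invariant subspace of $\ker t^+$ meets $V$ trivially. It is then concentrated at $i$, hence killed by $\alpha_i^+$, hence zero. The converse is clear.

\subsection{Strings}

Fix a sequence $i_1,i_2,\dots$ containing every vertex infinitely often. For $p\in\fL_\nu$, put $a_1:=\dim_{k_{i_1}}\operatorname{coker}\beta_{i_1}$, and pass to the subobject obtained by replacing $V_{i_1}$ with $\im\beta_{i_1}$. Repeat this with $i_2$, and so on. As $x$ is nilpotent, we eventually reach zero. The result is the \emph{string} $\ba(p)=(a_1,a_2,\dots)$ and a \emph{canonical flag} of invariant subspaces.

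Strings are defined in the same way on $\fL_\nu(\bC)$, except that an entry at a vertex with $d_i=2$ is a pair of integers. We call a string \emph{symmetric} if the members of each pair agree, and then identify it with a sequence of integers. Let $\mathcal S(\nu)$ be the set of symmetric strings that occur on $\fL_\nu(\bC)$.

\begin{lem}\label{lem:strings}
The set $\mathcal S(\nu)$ is in bijection with the irreducible components of $\fL_\nu(\bC)$ that are stable under conjugation, and it has $m(\nu)$ elements. For each $\ba\in\mathcal S(\nu)$ there is a point $z_\ba\in\fL_\nu$ with string $\ba$ near which $\fL_\nu$ is a manifold of dimension $D$.
\end{lem}

\begin{proof}
The first step is the standard one behind the geometric crystal~\cite{N98,KSa}. Work over $\bC$ on the unfolded graph, one vertex $i$ at a time. Let $p'\in\fL_{\nu'}(\bC)$ have $\beta_i$ surjective, which is an open condition. By~\eqref{eq:stable}, the points of $\fL_{\nu'+ai}(\bC)$ whose canonical flag passes to $p'$ at the vertex $i$ correspond to the subspaces
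\[
\im\alpha_i\subset V_i\subset\ker\beta_i,\qquad\dim(V_i/\im\alpha_i)=a .
\]
They form a Grassmannian of dimension $a(\langle h_i,\lambda-\nu'\rangle-a)=D(\nu'+ai)-D(\nu')$, or the empty set. By induction on the length of the string, each nonempty stratum of constant string is smooth and irreducible of dimension $D$. The closures of these strata are therefore the irreducible components.

Both conjugation and the involution of the unfolded graph act on strings by swapping the members of each pair. So they fix the same components, namely those with symmetric string. The number of components fixed by the involution is $m(\nu)$. This is Nakajima's theorem~\cite{N98} in the symmetric case, and a theorem of Xu and Savage~\cite{Sav} in general.

For a symmetric string, the same description holds on real points with $k_i$-subspaces of $N_i$. By induction each such stratum has a real point, and real points are then Zariski dense because the stratum is smooth and irreducible. Take for $z_\ba$ a real point of the stratum at which $\fL_\nu(\bC)$ is smooth.
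\end{proof}

\subsection{An upper bound}

Let $P$ be a connected component of the $\mathbb G_m$-fixed locus in $\fM_\nu(\bC)$. It is smooth and projective.

\begin{lem}\label{lem:connected}
The set $P(\bR):=P\cap\fM_\nu$ is connected or empty.
\end{lem}

\begin{proof}
For $p,p'\in\fM_\nu(\bC)$, consider Nakajima's complex~\cite[\S7.3]{N01}
\[
\Hom(V,V')\longrightarrow\mathcal E(V,V')\oplus\Hom(W,V')\oplus\Hom(V,W)\longrightarrow\Hom(V,V').
\]
Here $\mathcal E(V,V')$ has a summand $\Hom(V_i,V'_j)$ for each edge $i$---$j$ and each of its two directions. The maps are $\xi\mapsto(x'\xi-\xi x,-\xi s,t'\xi)$ and $(c,a,b)\mapsto\varepsilon x'c+\varepsilon cx+at+s'b$, with $\varepsilon$ the usual sign. The first map is injective by stability. The second is surjective, since its transpose is, up to signs, the first map for $(p',p)$. So the middle cohomology is a vector bundle $\mathcal T$ on $\fM_\nu(\bC)^2$. On the diagonal it is the tangent bundle.

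The triple $(0,-s',t)$ defines a section of $\mathcal T$. It vanishes exactly when some $\xi$ intertwines $p$ with $p'$, and such a $\xi$ is an isomorphism by stability. Taking $V'=V$ and $\xi=1$, we see that the section is represented by $p-p'$. Hence it vanishes exactly on the diagonal, and it does so transversally.

The construction is equivariant for $\mathbb G_m$ and for conjugation. Fix $p\in P(\bR)$, restrict to $\{p\}\times P(\bR)$, and take the real part of weight zero. We obtain a real vector bundle $\mathcal T_p$ on the compact manifold $P(\bR)$, with a section that vanishes only at $p$, transversally. Its top Stiefel--Whitney class is therefore the class of the point $p$.

The terms of the complex defining $\mathcal T_p$ depend on $p$ only through the dimensions of the weight spaces of $V$, and these are constant on $P$. So the Stiefel--Whitney classes of $\mathcal T_p$ do not depend on $p$. Thus all points of $P(\bR)$ have the same class modulo $2$, which means that $P(\bR)$ is connected.
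\end{proof}

\begin{prop}\label{prop:upper}
For every field $K$ we have $\dim_K H_D(\fL_\nu,\cO\otimes K)\le m(\nu)$.
\end{prop}

\begin{proof}
Let $\fL_P$ be the set of points of $\fL_\nu(\bC)$ whose limit at $\infty$ lies in $P$. These sets partition $\fL_\nu(\bC)$, and they can be ordered so that all initial unions are closed~\cite{BB}. Each is smooth and irreducible of dimension $D$ \cite[Theorem~5.8]{N94}. So their closures are the irreducible components, and by Lemma~\ref{lem:strings} exactly $m(\nu)$ of them are stable under conjugation. The others have no real points.

The real locus of $\fL_P$ is a manifold of dimension $D$. Each of its points flows to $P(\bR)$ under $\bR_{>0}$, so it is connected or empty by Lemma~\ref{lem:connected}. Its top Borel--Moore homology with coefficients in $\cO\otimes K$ has dimension at most one. The long exact sequences of the filtration give the bound.
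\end{proof}

\section{The real Hall algebra}\label{sec:hall}

We now realize the Verma module by functions on $E$. The identities are checked over finite fields and then carried over to $\bR$.

\subsection{From finite fields to the reals}

The following lemma expresses the principle that $\bR$ behaves like a field with $-1$ elements; compare~\cite{Ser}.

\begin{lem}\label{lem:transfer}
Let $X_1,\dots,X_r$ be projective schemes over a number field $L\subset\bR$, and let $c_1,\dots,c_r\in\cA$. Suppose that for almost all primes of $L$ that are inert in $L(\zeta)$, with residue field $\bF_q$, we have $\sum_jc_j(v)\,\#X_j(\bF_q)=0$ for both values $v=\pm\sqrt q$. Then $\sum_jc_j(\zeta)\,\chi(X_j(\bR))=0$.
\end{lem}

\begin{proof}
Separating even and odd powers of $v$, we may assume that $c_j(v)=b_j(v^2)$ with $b_j\in\bZ[q^{\pm1}]$. Let $\omega$ be the $\ell$-adic cyclotomic character, and consider the continuous function
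\[
g\longmapsto\sum_jb_j(\omega(g))\sum_n(-1)^n\operatorname{tr}\bigl(g^{-1},H^n(X_{j,\bar L},\mathbb Q_\ell)\bigr)
\]
on the absolute Galois group of $L$. By the Grothendieck trace formula it vanishes on the Frobenius elements of almost all inert primes. By the Chebotarev theorem it vanishes on every $g$ with $g(\zeta)=-\zeta$, in particular on complex conjugation. There $\omega=-1$, and the Lefschetz number on $X_j(\bC)$ is $\chi(X_j(\bR))$.
\end{proof}

\subsection{Functions on representation spaces}

Let $k$ be $\bR$ or $\bF_q$. We write $\int$ for integration with respect to the compactly supported Euler characteristic in the first case, and for summation in the second.

For a monomial $\theta_\bm$ of degree $\nu$, let $\Fl_\bm$ be the variety of flags $V=V^0\supset\dots\supset V^r=0$ in which $V^{l-1}/V^l$ is concentrated at $i_l$ and has dimension $a_l$. Let
\[
A_\bm\subset\Fl_\bm\times E
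\]
be the vector subbundle of pairs $(\phi,e)$ such that $\phi$ is invariant under the arrows of $e$. Let $f_\bm$ be the pushforward to $E$ of the constant function $1$ on $A_\bm$. It is $G$-invariant and does not depend on $t$. Put $\ell(\bm):=\dim_kA_\bm-\dim_k\Hom(V,W)$.

For $G$-invariant functions $f$, define
\[
\sF_j^{(a)}f(e):=\int_{V'}f(e|_{V'}),
\]
where $V'\subset V$ runs over the invariant subspaces with $V/V'$ concentrated at $j$ and of dimension $a$. If $i$ is a source of $\Omega$, then $\alpha_i$ is part of the datum $e\in E$. Let $E^i\subset E$ be the open set on which $\alpha_i$ is injective. On $E^i$ define
\[
\sE_i^{(a)}f(e):=\int_{V_i^+}f(e^+),
\]
where $V_i^+\subset N_i$ runs over the subspaces containing $\im\alpha_i$ with codimension $a$, and $e^+$ is obtained from $e$ by replacing $V_i$ with $V_i^+$.

\begin{prop}\label{prop:hall}
Let $k=\bR$ and $v=\zeta$. The assignment $\theta_\bm\mapsto v^{-\ell(\bm)}f_\bm$ extends to a linear map $\rho$ from $\bff_{R,\nu}$ to the $R$-valued constructible functions on $E$. If $i$ is a source, $y\in\bff_{R,\nu}$ and $n:=\dim_{k_i}N_i$, then
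\begin{align}
\rho(F_i^{(a)}y)&=v_i^{-a(\nu_i+n-w_i)}\,\sF_i^{(a)}\rho(y),\label{eq:F}\\
\rho(E_i^{(a)}y)&=v_i^{a(\nu_i-w_i)}\,\sE_i^{(a)}\rho(y)\qquad\text{on }E^i.\label{eq:E}
\end{align}
\end{prop}

\begin{proof}
First let $k=\bF_q$ and $v=\pm\sqrt q$. Up to rescaling each degree by a power of $v$, the map $\rho$ is Ringel's map to the twisted Hall algebra, in which the quantum Serre relations hold~\cite{Rin,Gre}. Any relation between monomials lies in the Serre ideal after multiplication by a nonzero Laurent polynomial. Hence $\rho$ is well defined in any given finite set of degrees once $q$ is large.

Counting dimensions gives
\[
\rho(\theta_j^{(a)}y)=v^{-ab_j(\nu)}\,\sF_j^{(a)}\rho(y),\qquad
b_j(\nu):=d_j\nu_j+\sum_{(j\to l)\in\Omega}[k_{jl}:k]\,\nu_l .
\]
As $i$ is a source, $b_i(\nu)=d_i(\nu_i+n-w_i)$, which proves~\eqref{eq:F}. Moreover $b_j(\nu)$ is independent of $\nu_i$ for $j\ne i$.

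All the operators $\sF_j:=\sF_j^{(1)}$ act on functions on $E^i$. For $j\neq i$ we have $\sE_i\sF_j=\sF_j\sE_i$. Indeed, both sides sum over the pairs $(V',V_i^+)$ such that $V_i^+$ lies in the space $N_i$ formed from $V'$. For $j=i$, a subspace $U\ne V_i$ of $N_i$ of dimension $\nu_i$ contributes once to each of $\sE_i\sF_i$ and $\sF_i\sE_i$ if $\dim(U\cap V_i)=\nu_i-1$, and not at all otherwise. Only the terms with $U=V_i$ remain, and so
\[
\sE_i\sF_i-\sF_i\sE_i=\frac{v_i^{2(n-\nu_i)}-v_i^{2\nu_i}}{v_i^2-1}=v_i^{n-1}[n-2\nu_i]_i .
\]
By~\eqref{eq:dimN}, the operators $v^{-b_j(\nu)}\sF_j$ and $v_i^{\nu_i-w_i}\sE_i$ therefore satisfy the recursion~\eqref{eq:verma}. Induction on the length of a monomial gives~\eqref{eq:E} for $a=1$. The general case follows from $\sE_i^a=v_i^{a(a-1)/2}[a]_i^!\,\sE_i^{(a)}$.

Now let $k=\bR$. Each assertion is an $\cA$-linear relation between functions of the form $f_\bm$ or $\sE_i^{(a)}f_\bm$. By Hardt's triviality theorem, these are constant on the pieces of a finite semialgebraic partition defined over the real algebraic numbers. So it suffices to check the relation at a point $e$ with coordinates in a number field $L\subset\bR$ and its extension $L(\zeta)$. The values at $e$ are Euler characteristics of real loci of projective $L$-schemes of flags. At almost every prime that is inert in $L(\zeta)$, the reductions of these schemes are the corresponding schemes for $\bF_{q^2}/\bF_q$. We conclude by Lemma~\ref{lem:transfer}.
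\end{proof}

\section{Geometric construction of Weyl modules}\label{sec:weyl}

From now on $k=\bR$. We turn the functions of Section~\ref{sec:hall} into homology classes.

\subsection{Characteristic cycles}

We recall Kashiwara's theory from~\cite[\S\S9.3--9.5, 9.7]{KS}. A constructible function $f$ on a real analytic manifold $X$ has a \emph{characteristic cycle} $\CC(f)$. It is a Borel--Moore cycle of dimension $\dim X$ on a closed conic isotropic subset of $T^*X$, with coefficients in the orientation sheaf of $X$. We use the following properties.
\begin{enumerate}
\item[(C1)] The map $\CC$ is additive, injective, local on $X$ and natural for isomorphisms.
\item[(C2)] For a closed submanifold $A$, the cycle $\CC(1_A)$ is the conormal bundle of $A$. It meets the graph of $d\varphi$ with sign $(-1)^u$ at a nondegenerate critical point of $\varphi|_A$ of index $u$.
\item[(C3)] For $g:Y\to X$, consider $T^*Y\xleftarrow{g_d}Y\times_XT^*X\xrightarrow{g_\pi}T^*X$. Then $\CC(g^*f)=g_{d*}g_\pi^!\CC(f)$ if $g$ is a submersion, and $\CC(g_*f)=g_{\pi*}g_d^!\CC(f)$ if $g$ is proper. Here $(-)^!$ is the Gysin pullback with supports.
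\end{enumerate}

The graph has no loops, so a map along an edge that preserves a flag in $\Fl_\bm$ lowers it strictly. It follows that the conormal bundle of $A_\bm$ is
\[
C_\bm=\{(\phi,p)\in\Fl_\bm\times T^*E\mid x\text{ preserves }\phi\text{ and }s=0\},
\]
embedded in $T^*\Fl_\bm\times T^*E$ with covector $\pm\mu(p)\in T^*_\phi\Fl_\bm$. By (C3), we obtain $\CC(f_\bm)$ by intersecting $C_\bm$ with $\Fl_\bm\times T^*E$ and projecting to $T^*E$. In particular,
\begin{equation}\label{eq:support}
\operatorname{supp}\CC(f_\bm)\subset\{p\mid\mu(p)=0,\ s=0,\ x\text{ preserves a flag in }\Fl_\bm\}.
\end{equation}
The stable points of this set lie over $\fL_\nu$. The cycle $\CC(f_\bm)$ is $G$-invariant, and $G$ has a bi-invariant orientation. So the restriction of $\CC(f_\bm)$ to the stable locus descends to a class
\[
c_\bm\in H_D(\fL_\nu,\cO).
\]
By Proposition~\ref{prop:hall}, we have a linear map
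\[
\Phi_\Omega:\bff_{R,\nu}\to H_D(\fL_\nu,\cO)\otimes R,\qquad\theta_\bm\mapsto\zeta^{-\ell(\bm)}c_\bm .
\]

The next lemma is where the value $v=\zeta$ meets the orientation of cycles.

\begin{lem}\label{lem:orientation}
For any two orientations $\Omega$ and $\Omega'$, the maps $\Phi_\Omega$ and $\Phi_{\Omega'}$ differ by a power of $\zeta$ depending only on $\nu$.
\end{lem}

\begin{proof}
Write $E_\Omega=E_0\oplus E_1$ and $E_{\Omega'}=E_0\oplus E_1^*$, and identify the orientations of $E_1$ and $E_1^*$ using a Euclidean metric. If $A_\bm=A_0\oplus A_1$ for $\Omega$, then $A'_\bm=A_0\oplus A_1^\perp$ for $\Omega'$. The map~\eqref{eq:rotate} identifies the connected manifolds $C_\bm$ and $C'_\bm$, so their cycles agree up to one sign.

To find this sign, choose a function $\varphi_0$ on $\Fl_\bm\times E_0$ with a nondegenerate minimum at a point $(\phi,0)$. The map~\eqref{eq:rotate} carries the graph of $d(\varphi_0+|e_1|^2/2)$ to the graph of $d(\varphi_0-|e_1|^2/2)$. The first function has index $0$ on $A_\bm$, and the second has index $u:=\operatorname{rank}A_1^\perp$ on $A'_\bm$. By (C2), the sign is $(-1)^u$, and so $c_\bm=(-1)^uc'_\bm$. Since $\ell(\bm)=\ell'(\bm)+\dim E_1-2u$, we get
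\[
\zeta^{-\ell(\bm)}c_\bm=\zeta^{-\dim E_1}\,\zeta^{-\ell'(\bm)}c'_\bm.\qedhere
\]
\end{proof}

We fix an orientation and write $\Phi:=\Phi_\Omega$.

\subsection{A basis of the middle homology}

A string $\ba\in\mathcal S(\nu)$ determines the monomial $\theta_\ba:=\theta_{i_1}^{(a_1)}\theta_{i_2}^{(a_2)}\cdots$, and hence a class $c_\ba$. We order strings lexicographically. A cycle of dimension $D$ on $\fL_\nu$ has a multiplicity at each of the points $z_\bb$ of Lemma~\ref{lem:strings}, once we choose local orientations there.

\begin{lem}\label{lem:triangular}
The cycle $c_\ba$ has multiplicity $\pm1$ at $z_\ba$, and multiplicity $0$ at $z_\bb$ for $\bb<\ba$.
\end{lem}

\begin{proof}
Suppose that $p\in\fL_\nu$ preserves a flag $\phi\in\Fl_\ba$. Then $V^1_{i_1}\supset\im\beta_{i_1}$. So the first entry of $\ba(p)$ is at least $a_1$, and in case of equality $V^1$ is the first term of the canonical flag. By induction $\ba(p)\ge\ba$, and in case of equality $\phi$ is the canonical flag. Together with~\eqref{eq:support}, this proves the second claim.

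Let $p\in T^*E$ represent $z_\ba$. There is exactly one point $(\phi,p)$ of $C_\ba$ over $p$. The same argument shows that $\phi$ has no nonzero first-order deformation preserved by $x$: the space $V^1_{i_1}$ must remain equal to $\im\beta_{i_1}$, and so on. In other words, at $(\phi,p)$ we have
\[
TC_\ba\cap(T\Fl_\ba\times0)=0 .
\]
Now $C_\ba$ is Lagrangian, and $T\Fl_\ba\times0$ is the symplectic orthogonal of the tangent space of $\Fl_\ba\times T^*E$. Hence $C_\ba$ meets $\Fl_\ba\times T^*E$ transversally at $(\phi,p)$, and the intersection is immersed in $T^*E$. Since $\Fl_\ba$ is compact, $\CC(f_\ba)$ is near $p$ the fundamental class of a submanifold of dimension $\dim E$. This proves the first claim.
\end{proof}

\begin{thm}\label{thm:main}
The classes $c_\ba$, for $\ba\in\mathcal S(\nu)$, form a basis of $H_D(\fM_\nu,\cO)$, which is thus free of rank $m(\nu)$. The group $H_{D-1}(\fM_\nu,\cO)$ is torsion-free. The map $\Phi$ induces an isomorphism
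\[
V_R(\lambda)\xrightarrow{\ \simeq\ }\bigoplus_\nu H_{D(\nu)}(\fM_\nu,\cO)\otimes R .
\]
\end{thm}

\begin{proof}
As $\fL_\nu$ is a compact polyhedron of dimension at most $D$, the group $H_D(\fL_\nu,\cO)$ is free. Its rank is at most $m(\nu)$ by Proposition~\ref{prop:upper}. Taking multiplicities at the points $z_\ba$ gives a homomorphism
\[
H_D(\fL_\nu,\cO)\longrightarrow\bZ^{\mathcal S(\nu)}\cong\bZ^{m(\nu)} .
\]
By Lemma~\ref{lem:triangular}, it sends the classes $c_\ba$ to a basis. So it is an isomorphism, and the $c_\ba$ form a basis. Proposition~\ref{prop:upper} for the finite prime fields, together with the universal coefficient theorem, now shows that $H_{D-1}$ has no torsion.

Suppose that $\theta_\bm$ ends with $\theta_i^{(a)}$, where $a>w_i$. Every point of the set~\eqref{eq:support} then has an invariant subspace of dimension $a$ concentrated at $i$. The kernel of $t$ on this subspace is nonzero and invariant, so the point is unstable. Thus $c_\bm=0$, and $\Phi$ factors through $V_R(\lambda)$. In each degree, the induced map is a surjection between free $R$-modules of rank $m(\nu)$. Hence it is an isomorphism.
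\end{proof}

\begin{ex}\label{ex:nonorientable}
Take two vertices $0,1$ with $d_0=d_1=1$, two arrows $x_1,x_2:0\to1$, and $\nu=w=(2,2)$. The stable part of the zero section of $T^*E$ gives an irreducible component of the core. For $\theta_\bm=\theta_0\theta_1\theta_0\theta_1$, the generic value of $f_\bm$ is the number of real eigenlines of $x_1^{-1}x_2$. So $c_\bm$ has multiplicity $\pm2$ on one open part of this component and multiplicity $0$ on another.

Suppose that the real locus of every component carried a cycle with generic multiplicity $\pm1$. By Theorem~\ref{thm:main}, these cycles would span $H_D\otimes\mathbb Q$. Every cycle would then have generic multiplicity of constant absolute value along each component, which $c_\bm$ does not. So some component carries no such cycle.
\end{ex}

\subsection{Hecke correspondences}

Fix $i$ and $a\geq1$, and put $\nu^+:=\nu+ai$. Let $\fP\subset\fM_\nu\times\fM_{\nu^+}$ be the set of pairs $(p,p^+)$ such that $p$ is isomorphic to a subobject of $p^+$. Denote its projections by $r$ and $r^+$.

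\begin{thm}\label{thm:hecke}
The space $\fP$ is a manifold of dimension $D(\nu)+D(\nu^+)$, and the maps $r$ and $r^+$ are proper. There is an isomorphism $\ori_\fP\cong r^*\cO\otimes(r^+)^*\cO$ such that, under $\Phi$,
\[
F_i^{(a)}=\zeta^{c}\,r^+_*\,r^!,\qquad E_i^{(a)}=\zeta^{c'}\,r_*\,(r^+)^!,
\]
where the integers $c$ and $c'$ depend only on $i$, $a$ and $\nu$.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:orientation}, we may assume that $i$ is a source. We first prove the corresponding formulas on cotangent bundles, and then take a symplectic quotient.

Let $E'$ be the sum of the summands of $E$ that do not involve $V_i$, and let $G':=\prod_{j\neq i}\mathrm{GL}(V_j)$. The quotients of $E^i(\nu)$ and $E^i(\nu^+)$ by the general linear groups at $i$ are
\[
X:=\Gr(\nu_i,N_i)\times E',\qquad X^+:=\Gr(\nu_i+a,N_i)\times E'.
\]
Every stable point of $T^*E$ lies over $E^i$. So $\fM_\nu$ is the symplectic quotient by $G'$ of the stable locus $U\subset T^*X$, and likewise for $U^+\subset T^*X^+$. By (C3), the class $\Phi(y)$ descends from the characteristic cycle of $\rho(y)$, viewed as a function on $X$.

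The operators $\sF_i^{(a)}$ and $\sE_i^{(a)}$ pull back and push forward along the submanifold
\[
Y:=\{V_i\subset V_i^+\subset N_i\}\times E'\ \subset\ X\times X^+,
\]
whose two projections are proper submersions. The subbundles $Y\times_XT^*X$ and $Y\times_{X^+}T^*X^+$ of $T^*Y$ meet transversally in
\[
C=\{(V_i\subset V_i^+,z)\mid z\in\operatorname{End}(N_i),\ \im z\subset V_i,\ zV_i^+=0\}\times T^*E' .
\]
Here $z=\alpha_i\beta_i$, so $C$ parametrizes a point together with a subobject. It is a connected Lagrangian correspondence, and its projections $\tilde r$ to $T^*X$ and $\tilde r^+$ to $T^*X^+$ are proper. By (C3) and base change,
\begin{equation}\label{eq:upstairs}
\CC(\sF_i^{(a)}f)=\tilde r^+_*\,\tilde r^!\CC(f),\qquad
\CC(\sE_i^{(a)}f^+)=\pm\,\tilde r_*\,(\tilde r^+)^!\CC(f^+),
\end{equation}
for a $G'$-invariant orientation of $C$ relative to $\ori_X\otimes\ori_{X^+}$. The sign is a single global one, because $C$ is connected.

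By~\eqref{eq:stable}, we have $\tilde r^{-1}(U)=(\tilde r^+)^{-1}(U^+)=:C^s$. The moment maps of $G'$ on $T^*X$ and $T^*X^+$ pull back to the same map $\mu'$ on $C$, and $\fP=(C^s\cap\mu'^{-1}(0))/G'$.

We claim that $\mu'$ is a submersion on $C^s$. Let $\xi\in\operatorname{Lie}G'$ annihilate the image of $d\mu'$ at $(p,p^+)$. Then $(\xi\cdot p,0)$ is symplectically orthogonal to $C$, hence tangent to $C$. This means that $\xi$ fixes the point of $T^*E'$, and that its action on $N_i$ commutes with $z$ and maps $V_i$ into $V_i^+$. Consequently the spaces $\xi(V_i)$ and $\xi_j(V_j)$, for $j\ne i$, form an invariant subspace of $V^+$ contained in $\ker t^+$. Stability forces $\xi=0$, which proves the claim.

So $\fP$ is a manifold of the stated dimension, it inherits the relative orientation of $C$, and $r$ and $r^+$ are proper. Moreover, $\tilde r$ and $\tilde r^+$ are transversal to the zero sets of the moment maps in $U$ and $U^+$. The Gysin maps in~\eqref{eq:upstairs} can therefore be computed inside these zero sets. Gysin maps and proper pushforwards also commute with pullback along principal $G'$-bundles, and this pullback is injective on cycles of top dimension. Hence the formulas~\eqref{eq:upstairs} descend to $\fP$. Combining them with~\eqref{eq:F} and~\eqref{eq:E} proves the theorem.
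\end{proof}

\section{Simple modules and real Springer fibers}\label{sec:applications}

Throughout this section, $K$ is a field with a ring map $R\to K$. Characteristic $2$ is allowed.

\subsection{The intersection form}

Since $\fM_\nu$ is oriented and $\cO\otimes\cO$ is trivial, the group $H_D(\fM_\nu,\cO)$ carries an intersection form. We declare different $\nu$ to be orthogonal.

\begin{thm}\label{thm:simple}
The radical of the intersection form on $V_R(\lambda)\otimes_RK$ is the unique maximal weight submodule. In particular, the multiplicity of $\lambda-\nu$ in the simple module of highest weight $\lambda$ over $K$ is the rank over $K$ of the intersection form of $\fM_\nu$.
\end{thm}

\begin{proof}
By the projection formula, $r^+_*r^!$ and $r_*(r^+)^!$ are adjoint up to sign. By Theorem~\ref{thm:hecke}, the operators $F_i^{(a)}$ and $E_i^{(a)}$ are then adjoint up to a unit on each weight space. So the radical is a submodule. It is proper, because $\fM_0$ is a point.

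Conversely, a proper weight submodule has no component of weight $\lambda$. By adjunction it is orthogonal to every vector $\theta_\bm\cdot1$, and these vectors span the module.
\end{proof}

\subsection{Real Springer fibers}

Let $\gamma=(\gamma_1\ge\gamma_2\ge\cdots)$ be a partition of $n\ge2$, with transpose $\gamma^t$. The real Springer fiber $\fB_\gamma(\bR)$ consists of the full flags in $\bR^n$ preserved by a nilpotent matrix of Jordan type $\gamma$. It has dimension $D=\sum_j(j-1)\gamma_j$, and it lies in the real Slodowy variety, a manifold of dimension $2D$.

The $(1^n)$-weight space of the quantum $\mathfrak{gl}_n$ Weyl module of highest weight $\gamma^t$ is the \emph{Specht module} $S(\gamma^t)$ for the Hecke algebra at $q=v^2$, in the convention of~\cite{Mat}. For $q=-1$, the $(1^n)$-weight space of the simple quotient over $K$ is nonzero exactly when $\gamma^t$ is $2$-restricted, that is, when the parts of $\gamma$ are distinct. These nonzero spaces are the simple modules of the Hecke algebra, each occurring once~\cite[Chapters 3 and 4]{Mat}.

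\begin{thm}\label{thm:springer}
The groups $H_D(\fB_\gamma(\bR),\bZ)$ and $H^D(\fB_\gamma(\bR),\bZ)$ are free, and their rank is the number of standard tableaux of shape $\gamma$. The real Hecke correspondences identify $H_D(\fB_\gamma(\bR),R)$ with the Specht module $S(\gamma^t)$ at $q=-1$. The intersection form of the real Slodowy variety is nonzero over $K$ exactly when the parts of $\gamma$ are distinct. Its nondegenerate quotients, for these $\gamma$, give every simple module of the Hecke algebra over $K$ once.
\end{thm}

\begin{proof}
Take type $A_{n-1}$ with all $d_i=1$. Let $w_i$ be the number of parts of $\gamma$ equal to $i$, so that $\lambda$ corresponds to $\gamma^t$. Choose $\nu$ with $\lambda-\nu=0$, which corresponds to the weight $(1^n)$. Then $\cO$ is trivial.

Maffei~\cite[Theorem~8]{Maf} identifies $\fM_\nu(\bC)$ with the Slodowy variety and $\fL_\nu(\bC)$ with $\fB_\gamma(\bC)$. His map is the unique solution of a system of equations with rational coefficients~\cite[Lemma~18]{Maf}, so it commutes with conjugation. The statements now follow from Theorems~\ref{thm:main}, \ref{thm:hecke} and~\ref{thm:simple}. The freeness of $H^D$ uses that $H_{D-1}$ is torsion-free.
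\end{proof}

\begin{rem}
For two Jordan blocks the components of $\fB_\gamma(\bR)$ are the tori of~\cite{ENW}, and their fundamental classes form a basis of the top homology. For more blocks, the classes $c_\ba$ take their place.

Theorem~\ref{thm:hecke} also explains the small rank noticed in~\cite{ENW}. Take type $A$ and $\lambda=N\omega_l$, where $\omega_l$ is a fundamental weight. This corresponds to $N$ Jordan blocks of size $l$. By skew Howe duality~\cite{CKM}, a closed $\mathfrak{sl}_N$ ladder web is a word in the divided powers, and it acts on the highest weight vector by the evaluation of the web. So the same word in the real Hecke correspondences computes this evaluation at $v=\zeta$, up to a power of $\zeta$. For a circle one gets the self-intersection of $\bP^{N-1}(\bR)$ in its cotangent bundle.
\end{rem}

\subsection{The composition algebra}

Let $E^0$ be the space $E$ for $W=0$. Let $\Lambda_\nu\subset T^*E^0$ be the real locus of Lusztig's nilpotent variety, given by $\mu(x)=0$ with $x$ nilpotent. We regard $\rho$ as taking values in functions on $E^0$.

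\begin{thm}\label{thm:microlocal}
The map $\rho$ is an isomorphism from $\bff_{R,\nu}$ onto the module of $G$-invariant $R$-valued constructible functions on $E^0$ whose characteristic cycle is supported on $\Lambda_\nu$.
\end{thm}

\begin{proof}
By~\eqref{eq:support}, $\rho$ takes values in this module. Choose $\lambda$ with $w_i\ge\nu_i$ for all $i$, so that $\bff_{R,\nu}$ is the part of degree $\nu$ of $V_R(\lambda)$. Given a function $f$ in the module, pull it back to $E$, take its characteristic cycle, restrict to the stable locus, and descend to $\fL_\nu$. This defines a map $\kappa$ to $H_D(\fL_\nu,\cO)\otimes R$.

The pulled-back cycle is the product of $\CC(f)$ with the zero section of $T^*\Hom(V,W)$, and every point with $t$ injective is stable. So $\kappa$ is injective by (C1). The composite $\kappa\rho=\Phi$ is bijective by Theorem~\ref{thm:main}. Hence $\rho$ is bijective.
\end{proof}

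\end{document}
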